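\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\csr}{\operatorname{csr}}
\newcommand{\Lg}{\operatorname{Lg}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\eps}{\varepsilon}

\title{Simple C$^*$-algebras are $K$-stable above their stable rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
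Let $A$ be a simple, unital, infinite-dimensional C$^*$-algebra of finite stable rank $n$. We prove that
\[
 \pi_k\bigl(\U(M_n(A))\bigr)\cong K_{k+1}(A)\qquad\text{for every }k\geq0,
\]
and that $n$ cannot be lowered in general. In particular, stable rank one implies $K$-stability for these algebras, with no assumption of nuclearity or comparison. The underlying result is a homotopical description of stable rank: $\sr(A)\leq n$ if and only if the unit sphere of $A^n\oplus F$ is contractible for every nonzero Hilbert $A$-module $F$. The same method gives the sharp inequality $\sr(C(X)\otimes A)\leq\sr(A)+\lceil\dim X/2r\rceil$ for every C$^*$-algebra whose irreducible representations have dimension at least $r$. The main tool is a general position theorem in which each parameter costs one copy of an arbitrarily small Hilbert module.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a unital C$^*$-algebra and let $\U_m(A)$ be the unitary group of $M_m(A)$. Stabilization and Bott periodicity give homomorphisms
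\begin{equation}\label{eq:kappa}
 \kappa_{m,k}:\pi_k(\U_m(A))\longrightarrow K_{k+1}(A)\qquad(m\geq1,\ k\geq0).
\end{equation}
Following Thomsen \cite{Thomsen}, $A$ is \emph{$K$-stable} if all of them are isomorphisms. Simplicity does not force this. Villadsen found simple algebras for which $\kappa_{1,0}$ is not surjective \cite{Villadsen02}, and Toms recently found one for which it is not injective \cite{Toms}. Injectivity can also fail for properly infinite algebras \cite{RRT}. Toms places his example within a broader question: which phenomena of homogeneous C$^*$-algebras can persist in simple ones?

One basic such phenomenon is that the unstable range grows with the degree. Over $C(X)$, no matrix size $m$ makes $\kappa_{m,k}$ bijective for all $k$. The general theory reflects this. The map $\kappa_{m,0}$ is bijective for $m\geq\sr(A)$, where $\sr$ is the stable rank, but the known bound for $\kappa_{m,k}$ increases linearly in $k$ \cite{Rieffel83,Rieffel87,CL}. The dependence on $k$ has been removed under additional structural hypotheses. These cover irrational noncommutative tori \cite{Rieffel87}, simple non-elementary algebras of real rank zero and stable rank one \cite{Zhang}, $\mathcal Z$-stable algebras \cite{Jiang}, and AF algebras without finite-dimensional representations \cite{SV}. See \cite{EHSSTW} for recent work on simple pure algebras.

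We show that no such hypothesis is needed. In a simple algebra of finite stable rank the growth of the unstable range cannot persist, and the stable rank is exactly the point at which homotopy theory becomes stable. For a Hilbert $A$-module $N$, write
\[
 S(N)=\{\xi\in N:\langle\xi,\xi\rangle=1_A\}.
\]

\begin{theorem}\label{thm:main}
Let $A$ be a simple, unital, infinite-dimensional C$^*$-algebra and let $n\geq1$. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\sr(A)\leq n$.
\item $S(A^n\oplus F)$ is connected for every nonzero Hilbert $A$-module $F$.
\item $S(A^n\oplus F)$ is contractible for every nonzero Hilbert $A$-module $F$.
\end{enumerate}
When they hold, $\kappa_{m,k}$ is an isomorphism for all $m\geq n$ and all $k\geq0$. More generally,
\[
 \pi_k\bigl(\U(pM_j(A)p)\bigr)\cong K_{k+1}(A)\qquad(k\geq0)
\]
for every projection $p\in M_j(A)$ with $p\geq1_{n-1}$ and $p\neq1_{n-1}$.
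\end{theorem}

The conclusion can fail for $p=1_{n-1}$, for every $n\geq2$ (Proposition~\ref{prop:sharp}). Taking $n=1$, we obtain all homotopy groups of the unitary group of any simple, unital, infinite-dimensional algebra of stable rank one. This class contains the infinite-dimensional simple diagonal AH algebras \cite{EHT} and the crossed products by free minimal $\Z^d$-actions of arbitrary mean dimension \cite{LiNiu}. Many of these have neither strict comparison nor real rank zero.

The method also applies without simplicity. It shows that the dimension of a parameter space is felt only through finite-dimensional representations.

\begin{theorem}\label{thm:rank}
Let $A$ be any C$^*$-algebra and let $X$ be a compact Hausdorff space.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\dim X=d<\infty$ and every irreducible representation of $A$ has dimension at least $r$, where $1\leq r<\infty$, then
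\[
 \sr(C(X)\otimes A)\leq\sr(A)+\Bigl\lceil\frac d{2r}\Bigr\rceil .
\]
\item If $A$ has no nonzero finite-dimensional representation, then
\[
 \sr(C(X)\otimes A)\leq\sr(A)+1,
\]
whatever the dimension of $X$.
\end{enumerate}
\end{theorem}

Both bounds are sharp. They improve the estimate $\sr(A)+\dim X$ of Rieffel and of Nagisa, Osaka and Phillips \cite{Rieffel83,NOP}. The case $r=1$, $X=[0,1]^2$ is the inequality asked for in \cite[Question~1.8]{Rieffel83}. (We recall that an argument for that special case has been put forward by T.~Sudo. We have not been able to consult it, and we claim no priority for that case.)

\begin{corollary}\label{cor:kstable}
Let $A$ be a unital C$^*$-algebra of stable rank $n<\infty$. Then $M_n(A)$ is $K$-stable if and only if $A$ has no nonzero finite-dimensional representation. In particular, a unital C$^*$-algebra of stable rank one is $K$-stable exactly when it has no such representation.
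\end{corollary}

Here is an outline of the proof. To contract a sphere $S(N)$, it is enough to perturb every map $[0,1]^d\to N$ so that its values have invertible inner product. Rieffel handles one parameter by a Euclidean algorithm on polynomial columns, at the price of one extra copy of $A$ \cite[Theorem~7.1]{Rieffel83}. We pay instead with one copy of a Hilbert module $H$. When $A$ is simple, $H$ can be any nonzero module, and every nonzero $F$ contains $d$ orthogonal copies of a suitable $H$. Thus one fixed $F$ pays for any number of parameters.

The difficulty is that $H^d$ need not be a direct summand of $F$, so the algorithm cannot treat its copies as rows. We avoid this in two steps. A linearization, in the manner of Higman's trick in algebraic $K$-theory, moves the parameter out of the original rows and into new rows which are direct summands by construction. We also strengthen the inductive statement so that it assumes only an inclusion of modules. The outcome resembles Stafford's theorem that the stable range of a Weyl algebra does not grow with the number of variables \cite{Stafford}, though we use none of his results.

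Section~\ref{sec:prelim} collects the background, and Section~\ref{sec:gp} proves the general position theorem. Section~\ref{sec:rank} deduces Theorem~\ref{thm:rank}. Section~\ref{sec:spheres} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:kstable}, and Section~\ref{sec:sharp} shows that the thresholds are attained.

\section{Preliminaries: stable rank and Hilbert modules}\label{sec:prelim}

\subsection*{A first look at the cost of a parameter}

The non-injective complex $(r+j)\times r$ matrices have real codimension $2j+2$. A family of such matrices with at most $2j+1$ parameters can therefore be perturbed to be injective. The number $j$ of extra rows does not depend on $r$. For $A=M_r$, a parameter thus costs only a small fraction of a copy of $A$. Our aim is to recover this count in algebras which may have no small projections.

\subsection{Stable rank}

A column $a\in B^n$ over a unital C$^*$-algebra $B$ is \emph{unimodular} if it has a left inverse, or equivalently if $a^*a$ is invertible. The \emph{stable rank} $\sr(B)$ is the least $n$ for which the unimodular columns are dense in $B^n$. For arbitrary $B$, let $B^+$ be obtained by adjoining a new unit, and set $\sr(B)=\sr(B^+)$. This agrees with the first definition when $B$ is unital. Multiplication by invertible scalar matrices shows that
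\begin{equation}\label{eq:relative}
 \sr(B)\leq n\iff\text{the unimodular columns over $B^+$ are dense in }e_1+B^n .
\end{equation}
The \emph{connected stable rank} $\csr(B)$ is the least $n$ such that the unimodular columns in $(B^+)^m$ form a connected set for every $m\geq n$.

We use the following results of Rieffel \cite[Proposition~1.7, Section~4, Theorems~5.1 and~6.1]{Rieffel83}.
\begin{enumerate}[label=(R\arabic*)]
\item The condition $\sr\leq n$ passes to ideals, quotients and inductive limits.
\item For compact Hausdorff $Y$, we have $\sr(C(Y))=\lfloor\dim Y/2\rfloor+1$. For any $B$, we have $\sr(M_k(B))=\lceil(\sr(B)-1)/k\rceil+1$.
\item We have $\csr(B)\leq\sr(B)+1$. For an ideal $I\subseteq B$,
\[
 \sr(B)\leq\max\{\sr(I),\sr(B/I),\csr(B/I)\}.
\]
\end{enumerate}
We also use Glimm's lemma in the following form (see \cite{RR}).
\begin{enumerate}[label=(G)]
\item If $B$ has an irreducible representation of dimension at least $d$, then there is a nonzero $*$-homomorphism $\psi:C_0((0,1])\otimes M_d\to B$.
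\end{enumerate}

\subsection{Hilbert modules}

Our reference is \cite{Lance}. We write $\K(M,N)$ for the compact operators from $M$ to $N$, the closed span of the maps $\theta_{\xi,\eta}(\zeta)=\xi\langle\eta,\zeta\rangle$. If $M$ is a closed submodule of $N$, complemented or not, then $\theta_{\xi,\eta}\mapsto\theta_{\xi,\eta}$ gives isometric inclusions
\begin{equation}\label{eq:extend}
 \K(M,W)\subseteq\K(N,W),\qquad\K(W,M)\subseteq\K(W,N).
\end{equation}
The first inclusion extends an operator from $M$ to $N$. An adjointable operator has an adjointable left inverse exactly when it is bounded below. We call such operators \emph{left invertible}.

For unital $A$ we identify $N$ with $\K(A,N)$. The left invertible elements form the open set
\[
 \Lg(N)=\{\xi\in N:\langle\xi,\xi\rangle\text{ is invertible}\}.
\]
It deformation retracts onto $S(N)$ through $\xi\mapsto\xi\langle\xi,\xi\rangle^{-t/2}$.

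The next lemma is a module form of Vaserstein's lemma on rectangular matrices \cite{Vaserstein,Rieffel83}.

\begin{lemma}\label{lem:vaserstein}
Let $A$ be unital with $\sr(A)\leq n$, put $E=A^{n-1}$, and let $M$ be any Hilbert $A$-module. Let $\iota:M\to M\oplus E$ be the inclusion. Then the left invertible operators are dense in $\iota+\K(M,M\oplus E)$.
\end{lemma}

\begin{proof}
First take $M=A^j$, so that we are considering all $(j+n-1)\times j$ matrices. The case $j=1$ is the hypothesis. For $j\geq2$, perturb the first column so that its last $n$ entries form a unimodular column. Elementary row operations then turn the first column into $e_1$. By induction, a small perturbation makes the lower right $(j+n-2)\times(j-1)$ block left invertible, and with it the whole matrix. Now undo the row operations.

For general $M$, it suffices to treat $\iota+\alpha x$, where
\[
 x\in\K(M,A^j),\qquad\alpha=(\alpha_1,\alpha_2)\in\K(A^j,M\oplus E),
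\]
since every finite sum of operators $\theta_{\xi,\eta}$ has the form $\alpha x$. By the first case, there are $\gamma$ close to $0$ and $\beta$ close to $\alpha_2$ such that
\[
 (1+\gamma+x\alpha_1,\ \beta):A^j\longrightarrow A^j\oplus E
\]
is bounded below. Put $x'=(1+\gamma)^{-1}x$ and $T'=(1+\alpha_1x',\ \beta x')$. Then $T'$ is close to $\iota+\alpha x$. For $u\in M$ and $\eta=x'u$ we have
\[
 (1+\gamma+x\alpha_1)\eta=x(1+\alpha_1x')u,\qquad\beta\eta=\beta x'u .
\]
Hence $\|\eta\|\leq C\|T'u\|$ for a constant $C$. Since $u=(1+\alpha_1x')u-\alpha_1\eta$, the operator $T'$ is bounded below.
\end{proof}

\subsection{The sphere fibration}

Let $\U(N)$ be the group of unitaries in $1+\K(N)$. For unital $A$, the group $\U(A\oplus N)$ acts on $S(A\oplus N)$, and the stabilizer of $(1,0)$ is $\U(N)$. If $\xi,\eta\in S(A\oplus N)$ are close, then
\[
 z=\theta_{\eta,\xi}+(1-\theta_{\eta,\eta})(1-\theta_{\xi,\xi})
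\]
is invertible and satisfies $z\xi=\eta$ and $z^*\eta=\xi$. Its unitary part sends $\xi$ to $\eta$ and depends continuously on $\eta$. Thus orbits are open and the orbit map has local sections. When the sphere is connected, we obtain the standard fibre bundle (compare \cite{CL,Rieffel87})
\begin{equation}\label{eq:fibration}
 \U(N)\longrightarrow\U(A\oplus N)\longrightarrow S(A\oplus N).
\end{equation}

\section{General position with parameters}\label{sec:gp}

A \emph{$d$-family} of operators is a norm-continuous operator-valued function on $[0,1]^d$. Families carry the supremum norm. The Hilbert modules between which they act do not depend on the parameters.

A compact operator on a non-finitely generated module is never left invertible. We therefore work with an approximate substitute.

\begin{definition}
Let $T$ be a $d$-family of adjointable operators from $P$ to $Q$, and let $\ell$ be a $d$-family in $\K(P,W)$. We say that $T$ \emph{controls $\ell$ up to $\eps$} if there is a $d$-family $p$ in $\K(Q,W)$ with
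\[
 \|\ell-pT\|<\eps .
\]
\end{definition}

This property is unchanged when $T$ is multiplied on the left by a family of invertible adjointable operators.

\begin{theorem}\label{thm:gp}
Let $A$ be unital with $\sr(A)\leq n$, and put $E=A^{n-1}$. Let $H$ be a Hilbert $A$-module, and let $I$ be the closed span of $\langle H,H\rangle$. Let $d\geq0$, and let $M_0,M,N$ be Hilbert $A$-modules such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item the inner products of $M_0$ and of $M$ take values in $I$, and
\item $M\oplus H^d$ is isomorphic to a closed submodule of $N$.
\end{enumerate}
Define $J:M_0\oplus M\to M_0\oplus N\oplus E$ by $J(u_0,u)=(u_0,0,0)$, and put
\[
 \mathcal A=J+\K(M_0\oplus M,\ M_0\oplus N\oplus E).
\]
For every $d$-family $\ell$ in $\K(M_0\oplus M,W)$ and every $\eps>0$, the $d$-families in $\mathcal A$ which control $\ell$ up to $\eps$ are dense among all $d$-families in $\mathcal A$.
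\end{theorem}

\begin{proof}
We fix $A$ and $H$ and use induction on $d$, for all $M_0,M,N,W$ at once. Let $T$ be the family to be approximated.

\smallskip\noindent
\emph{No parameters.}
Let $d=0$. Regard $M$ as a submodule of $N$, and write $T=J+k$. Using \eqref{eq:extend}, extend $k$ and $\ell$ to compact operators $\tilde k$ and $\tilde\ell$ on $M_0\oplus N$. Let $\iota$ be the inclusion of $M_0\oplus N$ in $M_0\oplus N\oplus E$. Fix $0<\delta<1$ and put $D=1_{M_0}\oplus\delta1_N$. Then
\[
 \iota D+\tilde k=(\iota+\tilde kD^{-1})D .
\]
By Lemma~\ref{lem:vaserstein}, there is a compact $k_1$ with $\|k_1\|<\delta$ such that $R=\iota D+\tilde k+k_1$ has a left inverse $R^-$.

Let $e$ belong to an approximate unit of $\K(M)$. By \eqref{eq:extend}, $1\oplus e$ is an adjointable operator from $M_0\oplus M$ to $M_0\oplus N$. Put
\[
 T'=R(1\oplus e)=J+\delta\,\iota(0\oplus e)+k(1\oplus e)+k_1(1\oplus e).
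\]
Then $T'\in\mathcal A$, and
\[
 \|T'-T\|\leq2\delta+\|k(1\oplus e)-k\|,\qquad(\tilde\ell R^-)T'=\ell(1\oplus e).
\]
Along the approximate unit, $k(1\oplus e)\to k$ and $\ell(1\oplus e)\to\ell$. This proves the case $d=0$.

\smallskip
Now let $d\geq1$, and write the parameters as $(s,t)\in[0,1]^{d-1}\times[0,1]$. A \emph{polynomial} will mean a polynomial in $t$ whose coefficients are $(d-1)$-families. Put $P=M_0\oplus M$ and $Q=M_0\oplus N\oplus E$.

\smallskip\noindent
\emph{Moving the parameter into new rows.}
By (a), the elements $\eta\langle g,h\rangle$ with $\eta\in P$ and $g,h\in H$ span a dense subspace of $P$. Moreover,
\[
 \theta_{\xi,\eta\langle g,h\rangle}=\theta_{\xi,h}\,\theta_{g,\eta}.
\]
So operators which factor compactly through $H$ span a dense subspace of $\K(P,Q)$. Approximate $T-J$ by a finite sum of such operators with scalar coefficient functions that are polynomial in $t$. We may then assume that
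\[
 T=J+\alpha x,
\]
where $\alpha\in\K(H^m,Q)$ is fixed and $x$ is a polynomial with values in $\K(P,H^m)$. Define
\[
 \Phi:P\oplus H^m\longrightarrow Q\oplus H^m,\qquad\Phi(u,\eta)=(Ju+\alpha\eta,\ \eta-xu).
\]
This is a family in the affine space $\mathcal A'$ obtained from $\mathcal A$ by replacing $M_0$ with $M_0\oplus H^m$. Put $\hat\ell(u,\eta)=\ell u$, $C=3+2\|x\|$ and $\eps'=\eps/C$.

We claim that it suffices to find families $\Phi'$ in $\mathcal A'$, arbitrarily close to $\Phi$, which control $\hat\ell$ up to $\eps'$. Indeed, write
\[
 \Phi'(u,\eta)=\bigl(J'u+\alpha'\eta,\ (1+\gamma)\eta-x'u\bigr),
\]
with $\|\gamma\|<1/2$ and $\|x'-x\|<1$. Put $Yu=(u,(1+\gamma)^{-1}x'u)$. Then $\|Y\|\leq C$, $\hat\ell Y=\ell$, and
\[
 \Phi'Y=(T',0),\qquad T'=J'+\alpha'(1+\gamma)^{-1}x' .
\]
The family $T'$ lies in $\mathcal A$ and tends to $T$ as $\Phi'$ tends to $\Phi$. If $\|\hat\ell-p\Phi'\|<\eps'$, multiplication by $Y$ gives $\|\ell-(p|_Q)T'\|<\eps$. This proves the claim.

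\smallskip\noindent
\emph{Row operations.}
A family in $\mathcal A'$ has one row $r_0$ with values in $Q$, and rows $r_1,\dots,r_m$ with values in $H$. Call it \emph{admissible} if $r_0$ is independent of $t$ and
\[
 r_i=\pr_i+(\text{a polynomial with compact coefficients})\qquad(1\leq i\leq m),
\]
where $\pr_i$ is the projection onto the $i$th copy of $H$. Let $\nu_i\geq0$ be the degree of $r_i$ in $t$. The family $\Phi$ is admissible.

Let $\mathcal G$ be the group generated by the operations
\[
 r_i\longmapsto r_i+qr_j\qquad(1\leq i\leq m,\ 0\leq j\leq m,\ j\neq i),
\]
where $q$ is a polynomial with compact coefficients. Each operation is left multiplication by a family of invertible operators in $1+\K(Q\oplus H^m)$. So $\mathcal G$ acts by homeomorphisms on the families in $\mathcal A'$, and it preserves admissibility and control.

Let $\mathcal O$ be an open neighbourhood of $\Phi$. The set $\mathcal G\mathcal O$ is open, and it is enough to find in it a family which controls $\hat\ell$ up to $\eps'$. Choose an admissible $\Psi=(r_0,\dots,r_m)$ in $\mathcal G\mathcal O$ for which $\nu_1+\dots+\nu_m$ is least.

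\smallskip\noindent
\emph{Division.}
We show that every $\nu_i$ is zero. Suppose not, and number the rows so that $\nu_1\geq1$ is the largest degree. Put
\[
 \Pi=\{i\geq1:\nu_i\geq1\},\qquad Z=\{i\geq1:\nu_i=0\}.
\]
Set $\nu_0=0$, and let $\lambda_i$ be the coefficient of $t^{\nu_i}$ in $r_i$. Thus $\lambda_0=r_0$. For $i\in\Pi$ the operator $\lambda_i$ is compact, and for $i\in Z$ it is $\pr_i$ plus a compact operator. Omit the row $\lambda_1$ and assemble the others into the $(d-1)$-family
\[
 \Lambda=(\lambda_i)_{i\neq1}:\ (M_0\oplus H^Z)\oplus(M\oplus H^\Pi)\longrightarrow(M_0\oplus H^Z)\oplus(N\oplus H^{\Pi\setminus\{1\}})\oplus E .
\]
It is the identity on $M_0\oplus H^Z$ and zero on $M\oplus H^\Pi$, up to a compact operator. Condition (a) holds for these modules. Condition (b) holds with $d-1$ in place of $d$, because
\begin{equation}\label{eq:count}
 (M\oplus H^\Pi)\oplus H^{d-1}\cong(M\oplus H^d)\oplus H^{\Pi\setminus\{1\}}
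\end{equation}
embeds in $N\oplus H^{\Pi\setminus\{1\}}$.

Apply the induction hypothesis to $\Lambda$ and the compact family $\lambda_1$. It gives $\Lambda'=(\lambda_i')_{i\neq1}$ arbitrarily close to $\Lambda$, and compact $(d-1)$-families $p_i$, such that
\[
 \lambda_1':=\sum_{i\neq1}p_i\lambda_i'
\]
is arbitrarily close to $\lambda_1$. Put $r_i'=r_i+t^{\nu_i}(\lambda_i'-\lambda_i)$ for $0\leq i\leq m$. For sufficiently small perturbations, $(r_0',\dots,r_m')$ is admissible and belongs to $\mathcal G\mathcal O$. Its degrees are at most the $\nu_i$. The operation
\[
 r_1'\longmapsto r_1'-\sum_{i\neq1}t^{\nu_1-\nu_i}p_ir_i'
\]
belongs to $\mathcal G$ and cancels the coefficient of $t^{\nu_1}$. This contradicts minimality.

\smallskip\noindent
\emph{Conclusion.}
The family $\Psi$ is therefore independent of $t$. Choose a polynomial $\sum_{j=0}^bt^j\ell_j$ with compact coefficients within $\eps'/2$ of $\hat\ell$. Apply the induction hypothesis to $\Psi$, with the modules $M_0\oplus H^m$, $M$, $N$, and the column $(\ell_0,\dots,\ell_b)$ with values in $W^{b+1}$. We obtain $\Psi'\in\mathcal G\mathcal O$ and compact families $q_j$ with
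\[
 \|\ell_j-q_j\Psi'\|<\frac{\eps'}{2(b+1)}\qquad(0\leq j\leq b).
\]
Then $\|\hat\ell-(\sum_jt^jq_j)\Psi'\|<\eps'$, as required.
\end{proof}

We need two special cases. For a C$^*$-algebra $B$, write $B_d=C([0,1]^d,B)$.

\begin{corollary}\label{cor:full}
Let $A$ be unital with $\sr(A)\leq n$. Suppose that a Hilbert $A$-module $F$ contains a copy of $H^d$, where $H$ is full. Then every continuous map $[0,1]^d\to A^n\oplus F$ is a uniform limit of continuous maps into $\Lg(A^n\oplus F)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:gp} with $M_0=0$, $M=A$, $N=A\oplus F$, $\ell=1_A$ and $\eps=1$. If $\|1-pT'\|<1$, then $T'$ is left invertible.
\end{proof}

\begin{corollary}\label{cor:ideal}
Let $d\geq1$, and let $I$ be a C$^*$-algebra which is generated as an ideal by the range of a $*$-homomorphism $\psi:C_0((0,1])\otimes M_d\to I$. Then $\sr(I_d)\leq\sr(I)+1$.
\end{corollary}

\begin{proof}
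Assume that $n=\sr(I)$ is finite, and put $A=I^+$. Let $h_i=\psi(\mathrm{id}\otimes e_{ii})$. The right ideals $\overline{h_iA}$ are mutually orthogonal and isomorphic as Hilbert modules. So $H=\overline{h_1A}$ satisfies $H^d\subseteq A$, and its inner products generate $I$.

Apply Theorem~\ref{thm:gp} with $M_0=I$, $M=0$ and $N=A$. The $d$-families in $\mathcal A$ are then the columns $T=e_1+k$ with $k\in(I_d)^{n+1}$. Take $\ell=k_1$, the first entry of $k$, and $\eps=1/2$. We obtain $T'=e_1+k'$ arbitrarily close to $T$, and a row $p$ over $I_d$, with $\|k_1-pT'\|<1/2$. If also $\|k'-k\|<1/2$, then
\[
 (e_1^*-p)T'=1+(k_1'-pT')
\]
is invertible in $(I_d)^+$. Now use \eqref{eq:relative}.
\end{proof}

\section{The stable rank of function algebras}\label{sec:rank}

A nonsimple algebra need not contain a small full submodule. We therefore apply Corollary~\ref{cor:ideal} to one subquotient at a time.

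\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We may assume that $n=\sr(A)$ is finite. First let $X=[0,1]^d$ with $d\geq1$. Put $l=\lceil d/2r\rceil$ in case (i), and $l=1$ in case (ii). In both cases $l\geq1$.

\smallskip\noindent
\emph{Every nonzero quotient $B$ of $A$ has a nonzero ideal $I$ with $\sr(I_d)\leq n+l$.}
By (R1), all ideals of $B$ have stable rank at most $n$. If $B$ has an irreducible representation of dimension at least $d$, the assertion follows from (G) and Corollary~\ref{cor:ideal}. This always happens in case (ii).

Otherwise $B$ is subhomogeneous. Let $k\geq r$ be the largest dimension of an irreducible representation of $B$. The common kernel of the irreducible representations of smaller dimension is a nonzero $k$-homogeneous ideal. Homogeneous algebras are locally trivial, so $B$ has a nonzero ideal $I\cong M_k(C_0(V))$. Let $\delta$ be the dimension of the one-point compactification $V^+$. Since $\sr(I)\leq n$, (R2) gives $\lfloor\delta/2\rfloor\leq k(n-1)$. The algebra $C_0(V\times[0,1]^d)$ is an ideal of $C(V^+\times[0,1]^d)$, whose spectrum has dimension at most $\delta+d$. Hence
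\[
 \sr\bigl(C_0(V\times[0,1]^d)\bigr)-1\leq\Bigl\lfloor\frac{\delta+d}2\Bigr\rfloor\leq\Bigl\lfloor\frac\delta2\Bigr\rfloor+\Bigl\lceil\frac d2\Bigr\rceil\leq k(n-1)+kl .
\]
Another application of (R2) gives $\sr(I_d)\leq n+l$.

\smallskip\noindent
\emph{Assembling the ideals.}
By (R1) and Zorn's lemma, there is an ideal $L\subseteq A$ which is maximal subject to $\sr(L_d)\leq n+l$. Suppose that $L\neq A$. Choose $I\subseteq A/L$ as above, and let $L'$ be its inverse image in $A$. Contracting the cube shows that the spaces of unimodular columns over $(I_d)^+$ and over $I^+$ are homotopy equivalent. Thus
\[
 \csr(I_d)=\csr(I)\leq n+1\leq n+l .
\]
Applying (R3) to the extension $0\to L_d\to L'_d\to I_d\to0$ gives $\sr(L'_d)\leq n+l$. This contradicts maximality. So $L=A$, and the theorem holds for cubes. It is trivial when $X$ is a point.

\smallskip\noindent
\emph{General spaces.}
Let $m$ denote the asserted bound. Suppose first that $X$ is a finite simplicial complex. For a closed simplex $\sigma$, consider the columns in $e_1+C(X,A)^m$ which are unimodular at every point of $\sigma$. They form an open set. It is dense by the case of cubes, since restriction to $\sigma$ is a surjection of Banach spaces and hence an open map. The intersection of these finitely many sets is dense and consists of unimodular columns.

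Now let $X$ be arbitrary. A partition of unity approximates any element of $C(X,A)^m$ by one which factors through the nerve of a finite open cover. If $\dim X=d$, the nerve can be chosen of dimension at most $d$. Perturb the column over the nerve and pull it back to $X$.
\end{proof}

\section{Spheres and unitary groups}\label{sec:spheres}

We repeatedly use one observation. Suppose that maps $[0,1]^{k+1}\to\Lg(N)$ are dense among maps $[0,1]^{k+1}\to N$. Then
\begin{equation}\label{eq:vanish}
 \pi_k(S(N))=0 .
\end{equation}
Indeed, a map from the boundary of the cube to $\Lg(N)$ extends to a map from the cube to $N$. Approximate the extension by a map into $\Lg(N)$. As $\Lg(N)$ is open, a close approximation is linearly homotopic in $\Lg(N)$ to the original map on the boundary. For $k=0$, the conclusion means that $S(N)$ is path connected.

\subsection{The simple case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
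(i)$\Rightarrow$(iii). Let $F\neq0$. By simplicity $F$ is full, so $A$ is a direct summand of some $F^j$. An irreducible representation of $A$ acts on an infinite-dimensional space $\mathcal H$. Consequently the induced irreducible representation of $\K(F)$ on $F\otimes_A\mathcal H$ is infinite-dimensional.

Given $d\geq1$, (G) provides a nonzero $\psi:C_0((0,1])\otimes M_d\to\K(F)$. The submodules $\overline{\psi(\mathrm{id}\otimes e_{ii})F}$ are orthogonal copies of a nonzero module $H$, which is again full. Corollary~\ref{cor:full} therefore applies for every $d$. By \eqref{eq:vanish}, all homotopy groups of $\Lg(A^n\oplus F)$ vanish. An open subset of a Banach space has the homotopy type of a CW complex. So this space is contractible, as is its deformation retract $S(A^n\oplus F)$.

(iii)$\Rightarrow$(ii) is immediate.

(ii)$\Rightarrow$(i). Let $a\in A^n$ and $\eps>0$, and put $w=(\eps-|a|)_+$, where $|a|=(a^*a)^{1/2}$. If $w=0$, then $a$ is unimodular. Otherwise let $F=\overline{wA}$ and $N=A^n\oplus F$. The vector $(a,w)$ belongs to $\Lg(N)$, which is connected.

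The invertible elements of $1+\K(N)$ act on $\Lg(N)$ with open orbits, because $1+\theta_{\eta-\xi,\,\xi\langle\xi,\xi\rangle^{-1}}$ sends $\xi$ to $\eta$ and is invertible for $\eta$ near $\xi$. Hence some invertible $g\in1+\K(N)$ sends $e_1$ to $(a,w)$. By \eqref{eq:extend}, we may regard $g$ as an invertible element of $M_{n+1}(A)$. Its first and last columns form a left invertible matrix
\[
 \begin{pmatrix}a&b\\ w&1+\gamma\end{pmatrix},\qquad b\in\overline{A^nw},\quad\gamma\in\overline{wAw}.
\]
Left invertibility is an open condition, so we may assume that $b=b'w$ and $\gamma=w\gamma'w$. Subtract the first column times $\gamma'w$ from the second. Then subtract the new second column times $w$ from the first. The result is the left invertible matrix
\[
 \begin{pmatrix}a-(b'-a\gamma')w^2&(b'-a\gamma')w\\ 0&1\end{pmatrix}.
\]
Thus $a+cw$ is unimodular for some $c\in A^n$.

We finish with the rescaling of Herman and Vaserstein \cite{HV}. For $\mu>0$, the column $a'=(a+cw)(1+\mu w)^{-1}$ is unimodular, and
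\[
 \|a'-a\|\leq\|cw(1+\mu w)^{-1}\|+\bigl\||a|\,\mu w(1+\mu w)^{-1}\bigr\|\leq\|c\|/\mu+\eps .
\]
Since $\mu$ and $\eps$ are arbitrary, $\sr(A)\leq n$.

Finally, assume (iii). For $p$ as in the statement, $N=pA^j$ has the form $A^{n-1}\oplus F$ with $F\neq0$. Each sphere $S(A^i\oplus N)$ with $i\geq1$ is contractible. By \eqref{eq:fibration}, every map in the sequence
\[
 \U(N)\longrightarrow\U(A\oplus N)\longrightarrow\U(A^2\oplus N)\longrightarrow\cdots
\]
is a weak homotopy equivalence. As $N$ is a summand of a free module, the direct limit of the groups $\pi_k$ is $K_{k+1}(A)$. Taking $p=1_m$ with $m\geq n$ gives the assertion about $\kappa_{m,k}$.
\end{proof}

\begin{corollary}\label{cor:cancel}
If $A$ is simple, unital, infinite-dimensional and of stable rank one, then $C(X)\otimes A$ has cancellation of projections for every compact Hausdorff space $X$.
\end{corollary}

\begin{proof}
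By passing to inductive limits and direct summands, assume that $X$ is a connected finite complex. Put $B=C(X)\otimes A$. It is enough to show that $P\oplus B\cong Q\oplus B$ implies $P\cong Q$ for finitely generated projective modules. If $P=0$, then $Q=0$ because $A$ is finite. Otherwise $P$ is a locally trivial bundle of nonzero Hilbert $A$-modules over $X$. By Theorem~\ref{thm:main}, the spheres $S(P_x\oplus A)$ form a fibre bundle with contractible fibres. Any two sections are therefore homotopic, and their orthogonal complements in $P\oplus B$ are isomorphic. Both $P$ and $Q$ occur as such complements.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{thm:range}
Let $A$ be unital with $\sr(A)\leq n$, and suppose that every irreducible representation of $A$ has dimension at least $r$, where $1\leq r\leq\infty$. For $m\geq n$, the map $\kappa_{m,k}$ is surjective if $k<2r(m-n+1)$, and bijective if $k+1<2r(m-n+1)$.
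\end{theorem}

\begin{proof}
If $k+1\leq2r(m-n+1)$, then Theorem~\ref{thm:rank} gives $\sr(A_{k+1})\leq m+1$. By \eqref{eq:vanish}, $\pi_k(S(A^{m+1}))=0$. The same holds with any larger integer in place of $m$. Now use the exact sequences of \eqref{eq:fibration} for $N=A^m,A^{m+1},\dots$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kstable}]
If $A$ has no nonzero finite-dimensional representation, take $r=\infty$ in Theorem~\ref{thm:range}. Conversely, let $A\to M_r$ be a unital $*$-homomorphism. The induced map $K_0(A)\to K_0(M_r)=\Z$ is nonzero. Its composite with $\kappa_{n,2k+1}$ factors through $\pi_{2k+1}(U(nr))$, which is finite for $k\geq nr$. That composite is therefore zero, so $\kappa_{n,2k+1}$ is not surjective.
\end{proof}

\section{The thresholds are attained}\label{sec:sharp}

For $A=M_r(C([0,1]))$ and $X=[0,1]^d$, (R2) gives equality in Theorem~\ref{thm:rank}(i). The remaining bounds are attained by Villadsen's algebras of the second type. The construction and the Chern class argument below follow \cite{Villadsen99,Villadsen02}.

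\begin{proposition}\label{prop:sharp}
For every $n\geq1$ there is a simple, unital, infinite-dimensional AH algebra $A$ such that $\kappa_{n,2n+1}$ is not surjective and
\[
 \sr(A)=n+1,\qquad\sr\bigl(C([0,1]^{2n+2})\otimes A\bigr)=n+2 .
\]
\end{proposition}

\begin{proof}
Let $X_1$ be a point and $E_1=\C$. Given a Hermitian bundle $E_i\to X_i$, choose a finite list of at least two points of $X_i$, with repetitions allowed. Let $V_i$ be the direct sum of the fibres at these points, and put $v_i=\dim V_i\geq2$. Define
\[
 X_{i+1}=X_i\times\C P^{nv_i},\qquad E_{i+1}=E_i\oplus(V_i\otimes L_i),
\]
where $L_i$ is the tautological line bundle on the new factor. Put $A_i=\Gamma(\End E_i)$. Map $A_i$ to $A_{i+1}$ by pullback on the first summand and by point evaluations on the second. Choose the $i$th list so that its projection to $X_j$ is $1/i$-dense for every $j\leq i$. Then every nonzero element of a stage becomes nonzero in all fibres of a later stage. Hence $A=\varinjlim A_i$ is simple.

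Put $\rho=\sum_{j<i}v_j$. Then $\dim X_i=2n\rho$, and $E_i$ has rank $\rho+1$. Over each simplex of a triangulation, (R2) bounds the stable rank by $\lceil n\rho/(\rho+1)\rceil+1\leq n+1$. Intersecting open dense sets as in Section~\ref{sec:rank} gives $\sr(A_i)\leq n+1$. Thus $\sr(A)\leq n+1$.

Suppose that $[1_A]\in K_0(A)$ lies in the range of $\kappa_{n,2n+1}$. By continuity, the same is true of $[1_{A_i}]$ for some $i$. Clutching then produces a vector bundle of rank $n(\rho+1)$ over $S^{2n+2}\times X_i$ with class
\[
 y=n[E_i]+\beta[E_i],
\]
where $\beta$ generates $\widetilde K^0(S^{2n+2})$. In rational cohomology, $c(\beta)=1+\sigma$ with $0\neq\sigma\in H^{2n+2}(S^{2n+2})$. Since $\beta$ has rank zero and $\sigma^2=0$, the splitting principle gives
\[
 c(\beta[L])=1+\sigma\,(1+c_1(L))^{-(n+1)}
\]
for every line bundle $L$. Put $h_j=c_1(L_j)$. Since $E_i=\C\oplus\bigoplus_{j<i}L_j^{v_j}$, we obtain
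\[
 c(y)=\prod_{j<i}(1+h_j)^{nv_j}\cdot\Bigl(1+\sigma+\sigma\sum_{j<i}v_j(1+h_j)^{-(n+1)}\Bigr).
\]
The $j$th term of the sum contributes nothing in the top degree, because $(1+h_j)^{nv_j-n-1}$ is a polynomial of degree less than $nv_j$. Therefore
\[
 c_{n(\rho+1)+1}(y)=\sigma\prod_{j<i}h_j^{nv_j}\neq0,
\]
which is impossible for a bundle of rank $n(\rho+1)$. So $\kappa_{n,2n+1}$ is not surjective, and Theorem~\ref{thm:main} gives $\sr(A)=n+1$.

If $\sr(C([0,1]^{2n+2})\otimes A)\leq n+1$, then $\pi_{2n+1}(S(A^{n+1}))=0$ by \eqref{eq:vanish}. The map $\U_n(A)\to\U_{n+1}(A)$ would then be surjective on $\pi_{2n+1}$. As $\kappa_{n+1,2n+1}$ is bijective, this contradicts what was just proved. The upper bound $n+2$ is Theorem~\ref{thm:rank}(ii).
\end{proof}

\section{Further perspective}

\subsection{The example of Toms}

The stages of the algebra $A$ in \cite{Toms} have rank $r_i+2$ over manifolds of dimension $4r_i+4$. The estimate used above gives $\sr(A)\leq3$. Thus, although $A$ is not $K_1$-injective, $M_3(A)$ is $K$-stable. So is every corner of a matrix algebra which properly contains $M_2(A)$.

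\subsection{Where simplicity enters}

Theorem~\ref{thm:gp} holds for every unital algebra of finite stable rank. Each parameter uses one copy of $H$, at the single step \eqref{eq:count}. Simplicity serves only to make every nonzero $H$ full, so that the supply of copies inside a fixed module is unlimited. Finite-dimensional representations limit that supply, and Theorem~\ref{thm:rank} measures their effect exactly.

\subsection{Infinite stable rank}

When $A$ is simple and $\sr(A)=\infty$, Theorem~\ref{thm:main} says that for each $n$ some sphere $S(A^n\oplus F)$ with $F\neq0$ is disconnected. It does not decide whether a matrix algebra over $A$ is $K$-stable. The algebra $\mathcal O_2$ is $K$-stable and has infinite stable rank, so the equivalence in Theorem~\ref{thm:main} has to be stated for spheres and not for the unitary groups of matrix algebras alone.

\end{document}
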